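\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\nod}{\mathrm{nod}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}

\title[Cohomology of moduli of Enriques surfaces]{Rational cohomology of the moduli spaces of Enriques surfaces and of unnodal Enriques surfaces}
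\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational cohomology, with its mixed Hodge structure, of the moduli space of complex Enriques surfaces and of the open subset of surfaces without smooth rational curves. The Poincar\'e polynomials are $1+t^{17}$ and $1+t+t^8+6t^9+10t^{10}$. The proof identifies both spaces with spaces of cuspidal plane quintics and resolves the discriminant by marking singular points. Elementary transformations at these points reduce each term of the resolution to configuration spaces and hyperplane arrangements. Both moduli spaces have trivial rational Chow ring and the Chow--K\"unneth generation property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Torelli theorem of Horikawa and Namikawa \cite{Hor,Nam}, isomorphism classes of complex Enriques surfaces are the points of a ten-dimensional quasi-projective variety $M$ with finite quotient singularities. An Enriques surface is \emph{nodal} if it contains a smooth rational curve, and \emph{unnodal} otherwise. The nodal surfaces form a divisor $M^{\nod}\subset M$, whose complement we denote by $M^{\un}$.

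Much is known about the geometry of $M$. Kond\=o \cite{Kon} proved that it is rational, by showing that it is birational to the moduli space of plane quintics with a cusp. Borcherds \cite{Bor} proved that it is quasi-affine, and Allcock \cite{All} that its orbifold universal cover is contractible. The relevant algebra of modular forms is free by a theorem of Wang and Williams \cite{WW}, so the Baily--Borel compactification is a weighted projective space.

Less is known about cohomology. The closest result is due to Fortuna \cite{For}, who computed the intersection Betti numbers of a GIT compactification of the space of Enriques surfaces of degree two. For moduli spaces of smooth objects, the standard tool is the method of Vassiliev \cite{Vas} and Gorinov \cite{Gor}. Tommasi \cite{Tom} applied it to curves of genus four, and Zheng \cite{Zhe} to trigonal curves of genus five. To our knowledge, the Betti numbers of $M$ and $M^{\un}$ have not been determined before.

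\medskip
\textbf{Convention:} We work over $\mathbb{C}$. Cohomology and Chow groups have rational coefficients, and root lattices are negative definite.

\subsection{Main results}

\begin{theorem}\label{thm:main}
The nonzero cohomology groups of the moduli space of unnodal Enriques surfaces are
\[
\begin{array}{c|ccccc}
k&0&1&8&9&10\\ \hline
H^k(M^{\un})&\QQ&\QQ(-1)&\QQ(-8)&\QQ(-9)^{\oplus 6}&\QQ(-10)^{\oplus 10}
\end{array}
\]
\end{theorem}

Recall that a variety $X$ has the \emph{Chow--K\"unneth generation property} (CKgP) if the product map $CH_*(X)\otimes CH_*(Y)\to CH_*(X\times Y)$ is onto for every $Y$; see \cite[\S 3]{CL}.

\begin{theorem}\label{thm:all}
The nonzero cohomology groups of $M$ are $H^0(M)=\QQ$ and $H^{17}(M)=\QQ(-9)$. Both $M$ and $M^{\un}$ have the CKgP, and both have Chow ring $\QQ$.
\end{theorem}

Theorem~\ref{thm:all} follows quickly once Kond\=o's birational model is made biregular. Nearly all of the work goes into Theorem~\ref{thm:main}. Together they also determine the compactly supported cohomology of the nodal divisor.

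\begin{corollary}\label{cor:nodal}
The nonzero groups $H^k_c(M^{\nod})$ are
\[
\begin{array}{c|ccccc}
k&3&9&10&11&18\\ \hline
H_c^k(M^{\nod})&\QQ(-1)&\QQ^{\oplus 10}&\QQ(-1)^{\oplus 6}&\QQ(-2)&\QQ(-9)
\end{array}
\]
\end{corollary}

\begin{remark}
The classes above remain nonzero on all finite covers, in particular on the moduli spaces of numerically polarized Enriques surfaces. We do not compute the full cohomology of these covers, and we do not treat integral coefficients.
\end{remark}

\subsection{Idea of the proof and outline of the paper}

We write $M^{\un}$ as the complement of a discriminant in $\bA^{10}/\mu_4$. As in Vassiliev's method, its cohomology is computed from the spaces $\cY_m$ of curves with $m$ marked singular points, with coefficients in the sign local system. The difficulty is that many singular points do not impose independent conditions.

We do not classify the possible singular sets. Instead, we regard the quintic as a trisection of a ruled surface and perform an elementary transformation at each marked point. This is the geometric form of the passage from a non-maximal cubic ring to an overring, an idea we take from the counting of cubic fields and trigonal curves \cite{BST,Zha}. For $m\geq 2$ it leaves nine strata. Five of them have no cohomology, and the other four can be computed by hand.

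\begin{itemize}
\item Section~\ref{sec:background} recalls the period space and some facts about sign coefficients.
\item In Section~\ref{sec:quintics} we construct the model by plane quintics and prove Theorem~\ref{thm:all}.
\item In Section~\ref{sec:sieve} we resolve the discriminant and treat $\cY_m$ for $m\leq 4$.
\item Section~\ref{sec:aux} contains the auxiliary computations needed for larger $m$.
\item In Section~\ref{sec:five} we treat $\cY_5$. This is the only place where a differential has to be computed.
\item In Section~\ref{sec:sixseven} we treat $\cY_6$ and $\cY_7$, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:nodal}.
\end{itemize}

\section{Background}\label{sec:background}

\subsection{Periods of Enriques surfaces}

Let $N=U\oplus U(2)\oplus E_8(2)$ and
\[\Omega=\{[\omega]\in\PP(N\otimes\mathbb{C})\mid \omega^2=0,\ \omega\cdot\bar\omega>0\}.\]
The space $M$ is the quotient by $O(N)$ of the complement in $\Omega$ of the hyperplanes $r^\perp$ with $r\in N$, $r^2=-2$. A surface is nodal if and only if its period is orthogonal to some $r\in N$ with $r^2=-4$ and $r/2\in N^\vee$. For both statements see \cite{Nam}, and also \cite{Kon}.

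Following \cite{Kon,All}, we pass to $T=N^\vee(2)\cong U\oplus U(2)\oplus E_8$. Then $O(T)=O(N)$ and $T^\vee=\frac12N$, and the two statements become:
\begin{enumerate}
\item[(P1)] $M\subset\Omega/O(T)$ consists of the periods orthogonal to no $v\in T^\vee$ with $v^2=-1$.
\item[(P2)] $M^{\un}\subset M$ consists of the periods orthogonal to no $v\in T$ with $v^2=-2$.
\end{enumerate}

\subsection{Cohomology with sign coefficients}

Let $B_m(X)$ be the space of unordered $m$-tuples of distinct points of $X$, and $\sgn$ its sign local system. We identify $B_m(\bA^1)$ with the space of monic squarefree polynomials of degree $m$. The affine group of the line is denoted by $\Aff$. Besides the excision sequence, we use the following standard facts.
\begin{enumerate}
\item[(S1)] Let a finite group $\Gamma$ act on $X$, and let $\chi\colon\Gamma\to\{\pm1\}$ be a character. If every point of $X$ is fixed by some $\gamma$ with $\chi(\gamma)=-1$, then $H_c^*(X)^\chi=0$. Such loci can therefore be added or removed freely.
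\item[(S2)] Consequently $H^*_c(B_m(X),\sgn)=(H_c^*(X)^{\otimes m})^{\sgn}$. For $X=\bA^1$ and $m\geq2$ this vanishes. For $X=\Gm$ it is $\QQ$ in degree $m$ and $\QQ(-1)$ in degree $m+1$.
\item[(S3)] If $[X/H]$ is a Deligne--Mumford quotient stack and the pullback to $X$ of a local system has no compactly supported cohomology, then neither does the local system itself.
\item[(S4)] The cohomology of the complement of a hyperplane arrangement is the algebra of forms generated by the logarithmic differentials of its units \cite{Bri}. For a smooth divisor in a smooth variety, the connecting map of the excision sequence is Poincar\'e dual to the residue.
\end{enumerate}
When we list cohomology groups, those not listed are zero.

\section{Plane quintics and Enriques surfaces}\label{sec:quintics}

Let $V$ be the space of polynomials
\[f=x^3+a(t)x^2+b(t)x+c(t),\qquad a\text{ monic of degree }3,\quad \deg b\leq4,\quad\deg c\leq5,\]
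such that $\delta=b_4^2-4c_5\neq0$. Here $b_i$ and $c_i$ are the coefficients of $t^i$. The closure of $\{f=0\}$ is a plane quintic with a cusp at infinity, and $\delta\neq0$ says that the cuspidal tangent meets it in two further distinct points.

Let $G$ be the group of substitutions
\[f\mapsto\lambda^{-9}f(\lambda t+\tau,\ \lambda^3x+\ell(t)),\qquad \deg\ell\leq1.\]
Its unipotent radical acts simply transitively on the possible $a$, and $\delta$ is multiplied by $\lambda^{-4}$. The slice $a=t^3$, $\delta=1$ therefore gives
\begin{equation}\label{eq:slice}
[V/G]\cong[\bA^{10}/\mu_4].
\end{equation}

The next proposition is a biregular form of Kond\=o's construction \cite{Kon}. It is the geometric counterpart of the freeness theorem of \cite{WW}.

\begin{proposition}\label{prop:model}
There is a closed curve $\Lambda\subset V/G$, homeomorphic to $\bA^1$, and an isomorphism $M\cong (V/G)\setminus\Lambda$. Under it, $M^{\un}$ corresponds to those $f$ for which the affine curve $f=0$ is smooth.
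\end{proposition}

\begin{proof}
Call an elliptic K3 surface with a section \emph{marked} if a fiber of type $I_k^*$ with $k\geq4$ is chosen. We use the standard theory of such surfaces \cite{Huy}.

\emph{Periods.} The fiber class and the section span a copy of $U$. The irreducible components of the root system of $U^\perp$ in the N\'eron--Severi lattice correspond to the reducible fibers. The marked fiber gives $D_{k+4}$, which has a unique subdiagram $D_8$. The sublattice $S=U\oplus D_8$ is primitive, because the only proper even overlattice of $D_8$ is $E_8$, which does not embed in $D_{k+4}$. Its orthogonal complement has the signature and discriminant form of $T$, hence is isometric to $T$ \cite{Nik}. So a marked surface has a period in $\Omega/O(T)$.

Every period occurs. Indeed, by surjectivity of the period map it belongs to a K3 surface whose N\'eron--Severi lattice contains $S$ primitively. Up to sign and the Weyl group, $U$ is spanned by a fiber and a section. The component of the root system containing the primitive sublattice $D_8$ must have type $D$, and all subsystems $D_8$ in it are conjugate.

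The period also determines the marked surface. The discriminant form of $D_8$ has only one nontrivial automorphism, which is induced by the diagram symmetry. So a Hodge isometry between the lattices $T$ of two marked surfaces extends to $H^2$, respecting the fiber class, the section and $D_8$. After composing with an element of the Weyl group of $U^\perp$, it is induced by an isomorphism, by the Torelli theorem. This isomorphism respects the marked fibers.

A root of $D_{k+4}$ that is neither in $D_8$ nor orthogonal to it projects to a vector of square $-1$ in $T^\vee$. Conversely, a vector of square $-1$ in $T^\vee$ orthogonal to the period glues with a vector of square $-1$ in $D_8^\vee$ to give such a root. By (P1), $M$ therefore corresponds to $k=4$. By (P2), $M^{\un}$ corresponds to $k=4$ with no other reducible fiber.

\emph{Equations.} Put the marked fiber at $t=\infty$ and write the surface as $y^2=x^3+ax^2+bx+c$, with coefficients of degrees at most $4,8,12$. The local coordinates at infinity are $s=1/t$ and $s^4x$. The fiber has type $I_k^*$ exactly when the differences of the three roots have valuations $1,1,1+k/2$. For $k\geq4$, translating by a polynomial of degree at most two in $s$ makes the valuations of the roots equal to $1,\geq3,\geq3$. This means $\deg a=3$, $\deg b\leq4$ and $\deg c\leq5$, and we scale $a$ to be monic. Then $k=4$ if and only if $\delta\neq0$. The remaining coordinate changes form the group $G$.

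For $f\in V$, the equation $y^2=f$ defines a K3 surface unless it is non-minimal at a finite point. This is a closed condition, and it says that $f$ is equivalent to
\[x^3+(t^3+\alpha t^2)x^2+\beta t^4x,\qquad\beta\neq0.\]
The discriminant is $\beta^2t^{12}((t+\alpha)^2-4\beta)$, so the non-minimal point is unique. These orbits are thus classified by $\alpha^2/\beta\in\bA^1$, and they form the curve $\Lambda$.

The period map $(V/G)\setminus\Lambda\to M$ is now a holomorphic bijection of normal varieties. It is algebraic by Borel's theorem \cite{Borel}, hence an isomorphism. Finally, all fibers over $\bA^1$ are irreducible if and only if the affine surface $y^2=f$ is smooth, that is, if and only if the curve $f=0$ is smooth. The curves parameterized by $\Lambda$ are singular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By \eqref{eq:slice} and excision, $H_c^{20}(M)=\QQ(-10)$ and $H^3_c(M)=\QQ(-1)$. Poincar\'e duality gives the first assertion. Both $M$ and $M^{\un}$ are images of open subsets of $\bA^{10}$ under finite maps. So their Chow rings are trivial, and they have the CKgP by \cite[\S3]{CL}.
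\end{proof}

\section{Resolving the discriminant}\label{sec:sieve}

\subsection{The spectral sequence}

Blowing up the cusp, we regard $f\in V$ as a curve $C\in|3E+5F|$ on $\mathbb{F}_1$. Here $E$ is the negative section and $F$ is a fiber of the projection to the $t$-line. We have $C|_E=2P$, where $P$ lies over $t=\infty$, and $C$ meets the fiber through $P$ in three distinct points. Every curve with these two properties comes from an $f\in V$, unique up to $G$. Such a curve is reduced, contains no fiber, and has all its singular points in the affine plane.

Let $\cY_m$ be the quotient stack by $G$ of the space of pairs $(f,Z)$, where $Z$ is a set of $m$ singular points of $C$.

\begin{lemma}\label{lem:ss}
There is a spectral sequence of mixed Hodge structures
\[E_1^{m,k}=H_c^k(\cY_m,\sgn)\ \Longrightarrow\ H_c^{m+k}(M^{\un}).\]
\end{lemma}

\begin{proof}
The map $\pi\colon\cY_1\to\cY_0$ is finite. Let $j$ be the inclusion of the complement of its image. The complex
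\[0\to j_!\QQ\to\QQ\to\pi_*\QQ\to\textstyle\bigwedge^2\pi_*\QQ\to\cdots\]
is exact, since its stalk at a singular curve is the augmented cochain complex of a simplex. The sheaf $\bigwedge^m\pi_*\QQ$ is the sign part of the direct image of $\QQ$ from the $m$-fold fiber power of $\pi$. By (S1), its compactly supported cohomology is $H^*_c(\cY_m,\sgn)$.
\end{proof}

\subsection{Elementary transformations}

\begin{definition}
An \emph{$m$-triple} $(\Sigma,E,C)$ consists of a $\PP^1$-bundle $\Sigma\to\PP^1$, a section $E$ with $E^2=m-1$, and a divisor $C\in|3E+(5-2m)F|$ not containing $E$, such that
\begin{enumerate}
\item[(a)] $C|_E=2P+r_1+\dots+r_m$ for distinct points $P,r_1,\dots,r_m$;
\item[(b)] $C$ meets the fiber through $P$ in three distinct points.
\end{enumerate}
\end{definition}

Note that $C$ is then smooth at $P$ and tangent to $E$ there.

\begin{lemma}
The stack $\cY_m$ is the moduli stack of $m$-triples, and $\sgn$ is the sign local system of the points $r_i$.
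\end{lemma}

\begin{proof}
The points of $Z$ lie off $E$, and they lie in distinct fibers because $C\cdot F=3$. For each $z\in Z$, blow up $z$ and subtract twice the exceptional curve from the total transform of $C$. Then contract the strict transform of the fiber to a point $r$. The contracted curve has intersection number one with each of the transforms of $E$ and $C$, which are disjoint near it. So $E^2$ increases by one, and the new $E$ and $C$ meet transversally at $r$.

Conversely, blow up $r$ and take the strict transform of $C$. It has intersection number two with the strict transform of the fiber. Contracting the latter gives a point of multiplicity at least two. These constructions are mutually inverse and work in families.
\end{proof}

Let $m\geq2$. Let $L\subset\Sigma$ be a section of minimal self-intersection $-n$, and put $d=L\cdot E\geq0$. Then
\[m-1=n+2d,\qquad C\cdot L=3d+5-2m.\]
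By (b), $L$ occurs at most once in $C$. Hence $C\cdot L\geq-n$, that is, $d\geq m-4$. So the spaces $\cY_m$ with $m\geq2$ are stratified by the loci $\cY_{m,d}$ with
\[(m,d)=(2,0),\ (3,0),\ (3,1),\ (4,0),\ (4,1),\ (5,1),\ (5,2),\ (6,2),\ (7,3).\]

We keep $P$ over $t=\infty$. Choose fiber coordinates $(u:v)$ with $L=\{v=0\}$. Then $E$ is given by $(u:v)=(e_1:e_0)$, for coprime binary forms of degrees $d+n$ and $d$, which we write as polynomials in $t$. The equation of $C$ is
\[g=\sum_{i=0}^3g_i(t)u^{3-i}v^i,\qquad\deg g_i\leq 3d+5-2m+in.\]
Let $\bar g_i$ be the coefficient of $g_i$ in this maximal degree. Condition (a) says that $h=g(e_1,e_0)$ is squarefree of degree exactly $m$, and we scale $g$ so that $h$ is monic. Condition (b) says that $\sum\bar g_iu^{3-i}v^i$ has distinct roots.

For $(m,d)=(4,1)$ and $(5,1)$ we have $P\notin L$. Otherwise $C\cdot L\leq0$ would force $L\subset C$, whereas $L$ is transverse to $E$. So in these two cases we may take $(e_1,e_0)=(1,t)$, and only the scaling of $t$ remains.

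\subsection{At most four marked points}

\begin{proposition}\label{prop:small}
We have $H_c^{20}(\cY_0)=\QQ(-10)$ and $H_c^{18}(\cY_1)=\QQ(-9)$. For $m=2,3,4$ we have $H_c^*(\cY_m,\sgn)=0$.
\end{proposition}

\begin{proof}
For $m=0$ use \eqref{eq:slice}. For $m=1$, move the singular point to the origin, remove the linear term of $a$ and set $\delta=1$. This gives $\cY_1\cong[\bA^9/\mu_4]$.

If $d=0$, take $(e_1,e_0)=(0,1)$, so that $h=g_3$. If $(m,d)=(3,1)$, take $(e_1,e_0)=(1,t)$, so that $h=\sum g_it^i$ with $\deg g_i\leq2$. In both cases $\bar g_3=0$, and $\bar g_0,\bar g_1,\bar g_2$ can be chosen independently of $h$. The space of admissible $g$ is therefore a product with one factor $B_m(\bA^1)$, and (S2) and (S3) apply.

If $(m,d)=(4,1)$, then $h=\sum g_it^i$ with $\deg g_i\leq i$. Now $\bar g_3=0$ and $\bar g_0=h(0)$, while $\beta=\bar g_1$ and $\gamma=\bar g_2$ are free. Up to a factor $\bA^1$, the space of admissible $g$ is the complement of
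\[\{\beta^2=4h(0)\gamma\}\subset B_4(\bA^1)\times\bA^1_\beta\times(\Gm)_\gamma.\]
The ambient space contributes nothing by (S2). The hypersurface is a double cover of $B_4(\bA^1)\times\Gm$. The part of its cohomology that is even under $\beta\mapsto-\beta$ vanishes by (S2). The odd part vanishes on every fiber over $B_4(\bA^1)$.
\end{proof}

\section{Auxiliary computations}\label{sec:aux}

Put
\begin{gather*}
W_0=(\bA^1\setminus\{\pm1\})^3,\qquad W=\{u\in W_0\mid u_i\neq\pm u_j\text{ for }i\neq j\},\\
R=\{u\in W\mid u_1+u_2+u_3\neq\pm1\}.
\end{gather*}
The group $S_3\times\{\pm1\}$ acts on these spaces. Let $\chi$ be the character that is $-1$ on transpositions and on $-1$. We will use two elementary facts about the involution $r\mapsto -r$:
\begin{itemize}
\item $H_c^1(\bA^1\setminus\{\pm1\})$ has one even and one odd class, both of weight zero, and $H^2_c=\QQ(-1)$ is even;
\item the odd part of $H_c^*(\bA^1\setminus\{0,\pm1\})$ is $\QQ$ in degree one.
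\end{itemize}

\begin{lemma}\label{lem:W}
We have
\begin{align*}
H_c^3(W)^\chi&=\QQ^{\oplus4}, & H_c^4(W)^\chi&=\QQ(-1)^{\oplus2},\\
H_c^3(R)^\chi&=\QQ^{\oplus6}, & H_c^4(R)^\chi&=\QQ(-1)^{\oplus2}.
\end{align*}
\end{lemma}

\begin{proof}
By (S1) we may work where the $u_i$ are distinct. The sign part of $H^*_c(W_0)$ is $\mathrm{Sym}^3H^1_c\oplus(\mathrm{Sym}^2H^1_c\otimes H^2_c)$. Its odd part is $\QQ^{\oplus2}$ in degree $3$ and $\QQ(-1)$ in degree $4$.

The three loci $u_i=-u_j$ are disjoint. One of them consists of the points $(r,-r,u_3)$ with $r\neq0,\pm1$ and $u_3^2\neq1,r^2$. We need the part of its cohomology that is odd in $r$ and even in $u_3$. Using the coordinate $(u_3^2-1)/(r^2-1)$, we find $\QQ^{\oplus2}$ in degree $2$ and $\QQ(-1)$ in degree $3$. The restriction maps vanish for weight reasons, which gives the result for $W$.

The two components of $W\setminus R$ are exchanged by $-1$. One of them is the complement, in the plane $\sum u_i=1$, of the six lines $u_i=\pm1$. These lines are disjoint where the coordinates are distinct. They form two $S_3$-orbits, represented by
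\[(r,-r,1),\quad r\neq0,\pm1,\qquad\text{and}\qquad(1+r,1-r,-1),\quad r\neq0,\pm2.\]
Each orbit contributes $\QQ$ in degree one, and the plane has no sign part. So $W\setminus R$ contributes $\QQ^{\oplus2}$ in degree $2$, which gives the result for $R$.
\end{proof}

\begin{lemma}\label{lem:res}
The residue along the exceptional divisor of the blow-up of $\bA^3$ at $(1,1,-1)$ is injective on $H^2(R)^\chi$.
\end{lemma}

\begin{proof}
For $\{i,j,k\}=\{1,2,3\}$ put
\[\varphi_i=d\log\frac{u_i-1}{u_i+1},\qquad\psi_i=d\log(u_i^2-1),\qquad\psi_i'=d\log(u_j+u_k).\]
The forms
\[\eta=\sum_{\sigma\in S_3}\sgn(\sigma)\,\varphi_{\sigma1}\wedge\psi_{\sigma2},\qquad\eta'=\sum_{\sigma\in S_3}\sgn(\sigma)\,\varphi_{\sigma1}\wedge\psi'_{\sigma2}\]
lie in $H^2(R)^\chi$. Let $\theta_1,\theta_2,\theta_3$ be the logarithmic differentials of $u_1-1$, $u_2-1$, $u_3+1$. Terms with a factor that is regular at $(1,1,-1)$ have no residue. Modulo such terms,
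\[\eta\equiv2\,\theta_1\wedge\theta_2,\qquad\eta'\equiv(\theta_1+\theta_3)\wedge\psi_2'-(\theta_2+\theta_3)\wedge\psi_1'.\]
The residues are $2(\theta_2-\theta_1)$ and $2(\psi_2'-\psi_1')+\theta_2-\theta_1$. They are linearly independent, and $H^2(R)^\chi$ has dimension two by Lemma~\ref{lem:W}.
\end{proof}

Next, let $\PP^3$ be the projective space of pairs of triples $(p,p')$ with $\sum p_i=\sum p_i'=0$. The group $\Gamma=S_3\wr S_2\subset S_6$ acts on it. Let $Q$ be the quadric $\sum p_i^2=\sum p_i'^2$. A point lies on $Q$ exactly when the monic cubics with roots $p$ and $p'$ differ by a constant. Let $Q^\circ\subset Q$ be the locus where all six coordinates are distinct.

\begin{lemma}\label{lem:Q}
The sign character of $\Gamma$ does not occur in $H_c^*(\PP^3\setminus Q)$ or in $H_c^*(Q^\circ)$.
\end{lemma}

\begin{proof}
The exchange of $p$ and $p'$ is an odd permutation. In suitable coordinates $Q$ is $xy=x'y'$, and the exchange is $(x,y)\leftrightarrow(x',y')$. It preserves each ruling, so it acts trivially on $H^*(Q)$, as well as on $H^*(\PP^3)$. This proves the first assertion.

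At a point of $Q\setminus Q^\circ$, either one cubic has a multiple root or the two cubics are equal. In both cases the point is fixed by an odd permutation, so (S1) gives the second assertion.
\end{proof}

\section{Five marked points}\label{sec:five}

\subsection{The stratum $\cY_{5,1}$}

\begin{proposition}\label{prop:51}
We have $H_c^6(\cY_{5,1},\sgn)=\QQ(-1)$ and $H_c^7(\cY_{5,1},\sgn)=\QQ(-2)$.
\end{proposition}

\begin{proof}
Here $g_0=0$, $g_1$ is constant, $\deg g_2\leq2$, and $h=t(g_1+g_2t+g_3t^2)$. Thus $g$ is determined by $h/t\in B_4(\Gm)$ and the two top coefficients of $g_2$. Condition (b) is $\bar g_2\neq0$. The scaling of $t$ acts simply transitively on the values of $\bar g_2$. So $\cY_{5,1}\cong B_4(\Gm)\times\bA^1$, and (S2) applies.
\end{proof}

\subsection{The stratum $\cY_{5,2}$}

Here $\Sigma=\PP^1_t\times\PP^1_z$, and $E$ is the graph of a map of degree two. Up to the choice of $z$, this map is determined by its involution $\iota$. The line bundle $\mathcal{O}(C-E)=\mathcal{O}(2L-F)$ has no cohomology. So every effective divisor of degree seven on $E$ is cut out by a unique $C$.

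Let $\cA\supset\cY_{5,2}$ be the stack obtained by weakening (b) to the condition that $C$ is smooth at $P$. The complement $\cD=\cA\setminus\cY_{5,2}$ is the locus where the other two points of $C$ in the fiber through $P$ coincide.

\begin{lemma}\label{lem:A}
We have $H_c^5(\cA,\sgn)=\QQ$ and $H_c^6(\cA,\sgn)=\QQ(-1)$.
\end{lemma}

\begin{proof}
The horizontal line through $P$ has intersection number one with $C$ and cuts out $P+\iota P$ on $E$. So $C$ is singular at $P$ if and only if it contains this line and the residual curve passes through $P$. This happens if and only if $\iota P$ is one of the $r_i$.

Where $\iota P=P$, we take $\iota t=-t$ and get $[B_5(\bA^1)/\Gm]$. Elsewhere we take $\iota t=1/t$ and get $[B_5(\Gm)/\pm1]$. Since $-1$ lies in the connected group $\Gm$, it acts trivially on cohomology. Now use (S2) and (S3).
\end{proof}

On $\cD$, choose $z$ so that $P$ has $z=0$ and the doubled point has $z=\infty$. After a translation of $t$, the equations are
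\begin{equation}\label{eq:D}
C:\ tz=\rho z^3+az^2+b,\qquad\qquad E:\ z(t^2+\alpha t+\beta)=bt+\epsilon,
\end{equation}
with scalar coefficients. The coefficient $b$ occurs twice because $C$ and $E$ are tangent at $P$. Only the scalings of $t$ and $z$ remain, so $\cD$ is open in $[\bA^6/\Gm^2]$. In particular $\cD$ is smooth, and $\cD'=\{\rho=0\}$ is a smooth divisor. Let $\cD^\circ=\cD\setminus\cD'$.

Eliminating $t$ from \eqref{eq:D} gives $z^2\Phi(z)$, where
\[\Phi=(\rho z^3+az^2+b)(\rho z^2+az+\alpha)+\beta z-\epsilon.\]
If $\tau,\tau'$ are the roots of $t^2+\alpha t+\beta$, then
\begin{equation}\label{eq:factor}
\Phi=(\rho z^3+az^2-\tau z+b)(\rho z^2+az-\tau')-(b\tau+\epsilon).
\end{equation}
The second equation in \eqref{eq:D} defines a section exactly when $b\tau+\epsilon\neq0$ for both choices of $\tau$. Assume this. Then $P$ is the only point of $C\cap E$ with $z=0$, so the contact at $P$ is exactly two if and only if $\Phi(0)\neq0$. Over $z\neq0,\infty$ the curve $C$ is a graph, so the intersection points there are simple if and only if the corresponding roots of $\Phi$ are. We write $(t_i,z_i)$ for the coordinates of $r_i$.

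\begin{lemma}\label{lem:pieces}
We have
\begin{align*}
H_c^4(\cD^\circ,\sgn)&=\QQ^{\oplus7}, & H_c^5(\cD^\circ,\sgn)&=\QQ(-1)^{\oplus2},\\
H_c^3(\cD',\sgn)&=\QQ^{\oplus4}, & H_c^4(\cD',\sgn)&=\QQ(-1)^{\oplus2}.
\end{align*}
\end{lemma}

\begin{proof}
On $\cD^\circ$ normalize $\rho=1$. The map $(a,\alpha,b,\beta,\epsilon)\mapsto\Phi$ is a triangular isomorphism onto the space of monic quintics. By \eqref{eq:factor}, we must exclude exactly the products of a cubic and a quadratic with the same sum of roots. So the $S_5$-cover $\widetilde\cD^\circ$ is the set of $(z_1:\dots:z_5)\in\PP^4$ with distinct nonzero coordinates that lie on none of the hyperplanes
\[H_{ij}=\Big\{2z_i+2z_j=\sum_k z_k\Big\}.\]

Where the coordinates are distinct and nonzero, the $H_{ij}$ are disjoint. On $H_{45}$, the functions
\begin{equation}\label{eq:u}
u_i=\frac{z_j+z_k-z_i}{z_4-z_5},\qquad\{i,j,k\}=\{1,2,3\},
\end{equation}
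identify this locus with $R$. The transposition $(45)$ acts as $-1$, so the sign character restricts to $\chi$. The sign part of $H_c^*(\Gm^5/\Gm)$ is $\QQ$ in degree $4$. Lemma~\ref{lem:W} now gives the result for $\cD^\circ$, together with an isomorphism
\begin{equation}\label{eq:iso}
H^4_c(R)^\chi\xrightarrow{\ \sim\ }H_c^5(\cD^\circ,\sgn).
\end{equation}

On $\cD'$ the curve $C$ contains the line $z=\infty$. By (a) it contains it only once, so $a\neq0$, and we normalize $a=1$. Let $r_4,r_5$ be the points on this line. Then $t_4\neq t_5$ are the roots of $t^2+\alpha t+\beta$, and $z_1,z_2,z_3$ are the roots of
\[\Phi=z^3+\alpha z^2+(b+\beta)z+b\alpha-\epsilon.\]
Thus $z_1,z_2,z_3$ and $\zeta=t_5-t_4$ are homogeneous coordinates on this component of the $S_5$-cover, and $z_1+z_2+z_3=t_4+t_5$. By \eqref{eq:factor}, $E$ is a section if and only if no $z_i$ equals $t_4$ or $t_5$. Hence the functions $u_i=(z_j+z_k-z_i)/\zeta$ identify the component with $W$. We get $H^*_c(\cD',\sgn)=H_c^*(W)^\chi$, and Lemma~\ref{lem:W} applies.
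\end{proof}

\begin{lemma}\label{lem:connecting}
The connecting map $H_c^4(\cD',\sgn)\to H_c^5(\cD^\circ,\sgn)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $q_{ij}\in\PP^4$ be the point with $z_i=z_j=1$ and all other coordinates zero. Work near the component of the cover of $\cD'$ considered above, with $a=1$. The equation of $C$ gives
\[z_i=-\rho^{-1}-t_i+O(\rho)\qquad\text{for }i=4,5.\]
Hence the local coordinates
\[z_1/z_5,\quad z_2/z_5,\quad z_3/z_5,\quad (z_4-z_5)/z_5\]
at $q_{45}$ vanish to first order along this component, and their ratios restrict to $(z_1:z_2:z_3:\zeta)$. So the ten components are, birationally, the exceptional divisors of the blow-up of $\PP^4$ at the points $q_{ij}$.

Both groups have dimension two, so it suffices to show that the dual residue map is injective. Let $\omega\in H^3(\widetilde\cD^\circ)^{\sgn}$ be a logarithmic form with no residue along these exceptional divisors. Let $\omega'\in H^2(R)^\chi$ be its residue along $H_{45}$. The point $q_{34}$ lies on $H_{45}$, and its coordinates \eqref{eq:u} are $(1,1,-1)$. Iterated residues commute up to sign, so $\omega'$ has no residue along the blow-up of this point. By Lemma~\ref{lem:res}, $\omega'=0$. The dual of \eqref{eq:iso} then gives $\omega=0$.
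\end{proof}

\begin{proposition}\label{prop:52}
We have $H^6_c(\cY_{5,2},\sgn)=\QQ(-1)$. The remaining cohomology has weight zero, lies in degrees at most $5$, and has Euler characteristic $-4$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:pieces} and~\ref{lem:connecting}, $H_c^*(\cD,\sgn)$ has weight zero, lies in degrees at most $4$, and has Euler characteristic $7-4=3$. Now use excision and Lemma~\ref{lem:A}.
\end{proof}

\section{Six and seven marked points}\label{sec:sixseven}

\subsection{The space $\cY_6$}

Here $\Sigma=\mathbb{F}_1$ and $C\cdot L=-1$, so $L\subset C$. Contract $L$ to a point $o\in\PP^2$. Then $E$ becomes a cubic with a double point at $o$, and $C-L$ becomes a conic $K$ not passing through $o$. By (a), there are two cases. Either $L|_E=2P$ and the cubic is cuspidal, or $L$ meets $E$ in two of the $r_i$ and the cubic is nodal.

\begin{proposition}\label{prop:6}
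We have $H_c^4(\cY_6,\sgn)=\QQ^{\oplus5}$ and $H_c^5(\cY_6,\sgn)=\QQ(-1)^{\oplus4}$.
\end{proposition}

\begin{proof}
\emph{The cuspidal locus contributes nothing.} Write the cubic as $y=t^3$, with $o$ at infinity. Write $K$ as $(y+\ell(t))^2=\beta(t)$, with $\deg\ell\leq1$ and $\deg\beta\leq2$. Then $h=k^2-\beta$, where $k=t^3+\ell$, and every monic sextic without $t^5$-term has a unique expression of this form. Condition (b) is $\deg\beta=2$. So the locus is open in $[B_6(\bA^1)/\Aff]$. By (S2) and (S3), it suffices to show that the two strata of the complement contribute nothing.

The stratum where $\beta$ is constant is $[Q^\circ/\Gamma]$, and Lemma~\ref{lem:Q} applies.

Where $\beta$ is linear, translate $t$ so that $\beta=\gamma^2t$. The roots of $h$ are the squares of the roots $y_i$ of $k(y^2)-\gamma y$, and they are distinct exactly when the $y_i$ are. Let $\sigma_j$ be the elementary symmetric functions of the $y_i$. By (S1), we need the sign part of the cohomology of
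\[\{\sigma_1=\sigma_3=0,\ \sigma_5\neq0\}\subset\PP^5.\]
This is the Segre cubic minus its fifteen planes. It is isomorphic to $M_{0,6}$, equivariantly up to an automorphism of $S_6$ \cite[\S9.4]{Dol}. The sign character does not occur in $H_c^*(M_{0,6})$, even for $S_5$, because $[M_{0,6}/S_5]=[B_5(\bA^1)/\Aff]$.

\emph{The nodal locus.} Let $L|_E=r_5+r_6$. Choose a coordinate on $E$ with $r_5=0$ and $r_6=\infty$, and let $w,s_1,\dots,s_4$ be the coordinates of $P,r_1,\dots,r_4$. The plane model of $E$ is determined by the constant $c$ such that three points are collinear exactly when their product is $c$. Put $\kappa=c/w$. The conic $K$ exists if and only if $s_1s_2s_3s_4=\kappa^2$, and it is then unique. Condition (b) says that $K$ is smooth at $P$, that is, $s_is_j\neq\kappa$ for $i\neq j$.

Modulo scaling, $x_i=s_is_4/\kappa$ (for $i=1,2,3$) and $w/s_4$ are coordinates on the torus of such data. We have $x_i/x_j=s_i/s_j$ and $x_ix_j=s_4/s_k$. Put $u_i=(x_i+1)/(x_i-1)$. Then the data with $r_1,\dots,r_6$ ordered in this way form the complement in $W\times\Gm$ of the four disjoint sections $w=s_i$.

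The group $S_4$ acts on $W$ as the Weyl group of $D_3$, and it acts trivially on the cohomology of the fiber $\Gm$. The transposition $(56)$ acts as $-1$ on $W$ and inverts the fiber. By (S1) we may replace $W$ by $W_0$. A class in $H_c^*(W_0)$ on which $S_4$ acts by the sign is either even in every $u_i$ or odd in every $u_i$.
\begin{itemize}
\item The even classes are $\QQ$ in degree $3$ and $\QQ(-1)$ in degree $4$. They must be paired with $H^1_c(\Gm)$.
\item The odd classes are $\QQ$ in degree $3$. They must be paired with $H_c^2(\Gm)$.
\end{itemize}
So $W\times\Gm$ contributes $\QQ$ in degree $4$ and $\QQ(-1)^{\oplus2}$ in degree $5$. The four sections contribute $H_c^*(W)^\chi$. The restriction map vanishes for weight reasons, and Lemma~\ref{lem:W} completes the proof.
\end{proof}

\subsection{The space $\cY_7$}

\begin{proposition}\label{prop:7}
We have $H_c^3(\cY_7,\sgn)=\QQ$.
\end{proposition}

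\begin{proof}
Here $\Sigma=\PP^1\times\PP^1$, and $C$ consists of three horizontal lines. Take them to be $z=0,1,\infty$, with $P$ on the last one. Then $E$ is the graph of $z=k/(k-k')$, where $k,k'$ are coprime squarefree monic cubics whose difference has degree exactly one. After a translation, their roots sum to zero. So $\cY_7$ is the quotient by $\Gamma$ of the locus in $\PP^3\setminus Q$ where all six coordinates are distinct.

By Lemma~\ref{lem:Q} and (S1), the larger locus where $k$ and $k'$ are only required to be squarefree has no sign part. In it the nine planes $p_i=p_j'$ are disjoint, since two common roots force $k=k'$. One of these planes is given by
\[p=(r+y,\ r-y,\ -2r),\qquad p'=(r+y',\ r-y',\ -2r),\]
with $y,y'\neq0,\pm3r$ and $y\neq\pm y'$. Its stabilizer is generated by the two sign changes and the exchange of $y$ and $y'$. All three are odd permutations, so by (S1) we may drop the condition $y\neq\pm y'$.

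The locus $r=0$ is $\Gm$, and the sign changes act trivially on its cohomology. The locus $r=1$ is $(\bA^1\setminus\{0,\pm3\})^2$. The part of its cohomology that is odd in both variables is $\QQ$ in degree $2$, and the exchange acts on it by $-1$. So the planes contribute $\QQ$ in degree $2$, and excision gives the result.
\end{proof}

\subsection{Assembling the spectral sequence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:small}, \ref{prop:51}, \ref{prop:52}, \ref{prop:6} and~\ref{prop:7}, the terms of positive weight in the spectral sequence of Lemma~\ref{lem:ss} are the following.
\[
\begin{array}{c|ccccc}
m&0&1&5&5&6\\ \hline
\text{term}&\QQ(-10)&\QQ(-9)&\QQ(-2)&\QQ(-1)^{\oplus2}&\QQ(-1)^{\oplus4}\\
\text{total degree}&20&19&12&11&11
\end{array}
\]
Each weight occurs in a single total degree, so all these terms survive.

The terms of weight zero come from $m=5,6,7$. They lie in total degrees at most $10$, and their Euler characteristic is $4+5+1=10$. The variety $M^{\un}$ is the quotient by $\mu_4$ of the complement of a hypersurface in $\bA^{10}$, so $H_c^k(M^{\un})=0$ for $k<10$. Therefore the weight zero part is $\QQ^{\oplus10}$ in degree $10$. Poincar\'e duality gives the theorem.
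\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nodal}]
The map $H_c^k(M^{\un})\to H_c^k(M)$ is an isomorphism for $k=20$. For every other $k$, its source or its target vanishes. The corollary follows from the excision sequence.
\end{proof}

\end{document}
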